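\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}\newcommand{\md}{\mathrm{d}}\newcommand{\mbi}{\mathbf{i}}
\newcommand{\LL}{\mathscr{L}}\newcommand{\DD}{\mathscr{D}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\mathrm{Re}\,}\renewcommand{\Im}{\mathrm{Im}\,}
\newtheorem{thm}{Theorem}\newtheorem{lem}{Lemma}[section]\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\title{The logarithmic Bramson correction and front selection\\
on the lattice $\Z^d$ without a maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the marginal stability conjecture for scalar lattice equations with a monotone saturating nonlinearity and finite-range couplings of arbitrary sign, under a nondegeneracy condition on the dispersion relation. The result holds in every dimension and in rational and irrational directions alike. For an open and dense set of steep data, the front moves at the linear spreading speed, has a logarithmic delay with coefficient $\frac{d+2}{2}$, and approaches a unique family of quasi-periodic fronts. No smallness, spectral stability or Diophantine condition is assumed. For weakly coupled chains we show that the delay is recorded in the wake: the solution converges to an equilibrium whose signs are governed by the phase $\kappa_*j+\beta_*\ln j$, and which is aperiodic whenever the leading edge oscillates in time.
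\end{abstract}

\noindent{\small{\bf Keywords:} lattice differential equations; Bramson correction; marginal stability; pattern-forming fronts; Green's function.}

\section{Introduction}

This paper is about the large time behavior of the Cauchy problem
\begin{equation}\label{eq}
\frac{\md}{\md t}u_j(t)=\sum_{n\in\Z^d}a_nu_{j+n}(t)-g(u_j(t)),\quad t>0,\ j\in\Z^d,\qquad u(0)=u^0\in\ell^\infty(\Z^d;\R).
\end{equation}
The real coefficients $a_n$ are finitely supported and may have any sign. The function $g\in\mathscr C^1(\R)$ has a locally Lipschitz derivative and satisfies
\[
g(0)=g'(0)=0,\qquad s\,g(s)\ge0,\qquad g(s)/s\to+\infty\ \text{ as }|s|\to\infty .
\]
The norm $\|u(t)\|_{\ell^\infty}$ is bounded by the solution of $y'=\|a\|_{\ell^1}y-\min(g(y),-g(-y))$. Let $M_0$ be the largest zero of the right-hand side. Then solutions are global, $\|u(t)\|_{\ell^\infty}\le\max(\|u^0\|_{\ell^\infty},M_0)$ and $\limsup_{t\to\infty}\|u(t)\|_{\ell^\infty}\le M_0$. Bounded entire solutions are bounded by $M_0$.

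The discrete Fisher-KPP equation with reaction $f$ corresponds to nonnegative couplings and $g(s)=f'(0)s-f(s)$ on $[0,1]$. A basic example with couplings of both signs is the Allen-Cahn lattice with competing interactions along one axis,
\begin{equation}\label{model}
\frac{\md}{\md t}u_j=a_0u_j+a(u_{j+e_1}+u_{j-e_1})-b(u_{j+2e_1}+u_{j-2e_1})+\sum_{i=2}^d(u_{j+e_i}+u_{j-e_i})-u_j^3,
\end{equation}
with $|a|<4b$. For $d=1$ it contains the standard discretization of the Swift-Hohenberg equation for every mesh size below $2$. It has no comparison principle, and its fronts create patterns.

For the Fisher-KPP equation on the line, Bramson \cite{Br} showed that the front lies at $c_*t-\frac{3}{2\lambda_*}\ln t+O(1)$. PDE proofs are given in \cite{HNRR,NRR}, and the coefficient $\frac{d+2}{2}$ in dimension $d$ is due to G\"artner \cite{Ga}. On $\Z$ the delay was obtained by Graham \cite{Gr} and by Besse, Faye, Roquejoffre and Zhang \cite{BFRZ}; see \cite{HW} for periodic lattices. All of these works rely on positivity.

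The delay is expected to be far more general. The marginal stability conjecture \cite{DL,vS} predicts that a saddle point of the dispersion relation selects both the speed of a pulled front and the wavenumber behind it. Formal asymptotics \cite{ES,SSES} add a universal logarithmic delay and a logarithmic drift of the phase. For parabolic equations on the line, selection has been proved for open sets of data under spectral assumptions on a given front: for pulled fronts with a constant wake in \cite{AS,Av}, and recently for pushed pattern-forming fronts in \cite{ACR,ACRS}. For the Swift-Hohenberg equation, the linear speed is known to be an upper bound \cite{CE,ESS}. To our knowledge, selection of a \emph{pulled pattern-forming} front has not been proved for any equation; see the discussions in \cite{ACR,HJ}. A lattice brings a further difficulty: such a front is in general neither stationary nor periodic in any moving frame.

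\paragraph{Main results.} Let $\sigma(\nu)=\sum_na_ne^{n\cdot\nu}$, so that $e^{\nu\cdot j+\sigma(\nu)t}$ solves the linearized equation. Our assumption is the usual saddle point condition.

\medskip\noindent{\bf Hypothesis (H).} \emph{There are $c_*,\lambda_*,k_*\in\R^d$ such that, with $\nu_*=-\lambda_*+\mbi k_*$,
\[
\nabla\sigma(\nu_*)=-c_*,\qquad \Re\sigma(\nu_*)=\lambda_*\cdot c_*>0 .
\]
The matrix $D=\frac12\nabla^2\sigma(\nu_*)$ has positive definite real part, and $\Re\sigma(-\lambda_*+\mbi\xi)<\lambda_*\cdot c_*$ for all real $\xi\not\equiv\pm k_*$ modulo $2\pi\Z^d$.}

\medskip
The vector $c_*$ is the linear spreading velocity in the direction $e_*=c_*/|c_*|$. For \eqref{model}, (H) holds in every direction as soon as the state $0$ is unstable (Appendix~\ref{app}). We write $\sigma_*=\sigma(\nu_*)$, $\omega_*=\Im\sigma_*$ and $\gamma=\frac{d+2}2$. We set $\K=\R$ if $k_*\equiv-k_*$, and $\K=\C$ otherwise. The Banach space $\mathcal X$ of steep data is defined by the norm
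\[
\|u^0\|_{\mathcal X}=\|u^0\|_{\ell^\infty}+\sum_j(1+|j|)^{d+3}e^{\lambda_*\cdot j}|u^0_j| .
\]
It contains all finitely supported data and, when $d=1$, all step-like data. The position of the level $m>0$ in the direction $e_*$ is
\[
r_m(t)=\sup\{r\in\R\ |\ |u_j(t)|\ge m\text{ for some $j$ with }|j-re_*|\le d+1\}.
\]

\begin{thm}\label{T1}
Assume (H). There exist $m_0>0$ and a continuous map $\alpha:\mathcal X\to\K$ with the following properties.
\begin{itemize}
\item[(i)] If $\alpha(u^0)\neq0$ and $0<m\le m_0$, then
\[
r_m(t)=|c_*|t-\frac{d+2}{2\,\lambda_*\cdot e_*}\ln t+O(1)\quad\text{as }t\to+\infty .
\]
\item[(ii)] If $f$ is finitely supported and $\sum_nf_ne^{-\nu_*\cdot n}\ne0$, then $\alpha(\varepsilon f)\neq0$ for all small $\varepsilon\neq0$.
\item[(iii)] If $g$ is nondecreasing, the open set $\{\alpha\ne0\}$ is dense in $\mathcal X$.
\end{itemize}
\end{thm}

The second theorem constructs the critical fronts and shows that they are selected. All of them are generated by a single hull function.

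\begin{thm}\label{T2}
Assume (H) and let $g$ be nondecreasing. There is a unique bounded continuous function $H:\K\to\R$ such that $H(Ae^{\nu_*\cdot j+\sigma_*t})$ is an entire solution of \eqref{eq} for every $A\in\K$, and
\begin{equation}\label{Hasym}
H(\zeta)=\ln(1/|\zeta|)\,\Re\zeta+O\big(|\zeta|\,|\ln|\zeta||^{1/2}\big)\quad\text{as }\zeta\to0 .
\end{equation}
If $\alpha=\alpha(u^0)\neq0$, then for every $K>0$
\begin{equation}\label{conv}
u_j(t)-H\big(\alpha\,t^{-\frac{d+2}2}e^{\nu_*\cdot j+\sigma_*t}\big)\longrightarrow0\quad\text{as }t\to+\infty,
\end{equation}
uniformly for $|j-c_*t|\le t^{1/4}$ and $\lambda_*\cdot(j-c_*t)\ge-\gamma\ln t-K$. When $d=1$, the first restriction can be dropped.
\end{thm}

Set
\[
\kappa_*=k_*+\frac{\omega_*\lambda_*}{\lambda_*\cdot c_*},\qquad \beta_*=\frac{\gamma\,\omega_*}{\lambda_*\cdot c_*}.
\]
The function in \eqref{conv} is the front with parameter $A=\alpha e^{\mbi\beta_*\ln t}$, evaluated at the delayed time $t-\gamma\ln t/(\lambda_*\cdot c_*)$. So if $\omega_*\neq0$, the solution drifts forever around a circle of fronts, at the logarithmic rate predicted in \cite{SSES}.

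For the Fisher-KPP equation, part (ii) and the comparison principle give $\alpha>0$ for all nontrivial steep data with values in $[0,1]$. We then recover the delay of \cite{BFRZ} for small levels. If $f'\le f'(0)$, we also obtain convergence to a single front in the above region.

The last theorem follows the solution into the wake, in the regime where sites are pinned.

\begin{thm}\label{T3}
Let $d=1$, $g(s)=s^3$, $a_0=1$ and $\sum_{n\neq0}|a_n|\le1/10$. Assume (H) with $c_*>0$ and $\K=\C$. There is a nonempty open set $\Theta\subset\R/2\pi\Z$, disjoint from $\Theta+\pi$, such that the following holds whenever $\alpha(u^0)\ne0$.

The solution converges pointwise to an equilibrium $u^\infty$. There is $\theta_\infty\in\R$ such that, with
\[
\theta_j=\kappa_*j+\beta_*\ln j+\theta_\infty,
\]
for every compact $\mathcal K\subset\Theta$ and all large $j$ one has $u_j^\infty\ge0.9$ if $\theta_j\in\mathcal K$, and $u_j^\infty\le-0.9$ if $\theta_j\in\mathcal K+\pi$. If $\omega_*\neq0$ or $\kappa_*/\pi\notin\mathbb Q$, then $u^\infty$ is not eventually periodic.

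For \eqref{model} with $a_0=1$, $0<b<1/20$ and any $\delta>0$, the set $\Theta$ contains $[-\frac\pi2+\delta,\frac\pi2-\delta]$ once $|a|$ is small enough.
\end{thm}

For \eqref{model} with $d=1$ and $a\ne0$, we have $\omega_*\neq0$, and $\kappa_*$ is strictly monotone in $a_0$ (Appendix~\ref{app}). Thus the selected wavenumber does not lock to the lattice.

We do not treat couplings that violate (H), nor the exceptional data with $\alpha=0$. We also do not prove that $\Theta\cup(\Theta+\pi)$ has full measure.

\paragraph{Strategy of proof.} As in \cite{ES,HNRR,BFRZ}, the guiding idea is that the nonlinearity acts on the leading edge as a Dirichlet condition at the front. Barriers are not available here, so we use two other facts. In the critical exponential weight, the linearized operator is dissipative on $\ell^2$ and the nonlinearity has a good sign. Related dissipativity arguments give the upper bounds of \cite{CE,ESS}. In the same weight, a bounded solution is exponentially small behind the front, whatever the wake does.

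The key step, Proposition~\ref{key}, turns these facts into a boundary Lipschitz estimate, in the spirit of large-scale regularity theory \cite{AL}. An energy inequality bounds the solution in a thin layer around the front by a small multiple of its size farther ahead. An exact representation formula, in which the Green's function is corrected by a continuum Poisson kernel, gives a bound in the other direction. Neither step linearizes about a front or uses a Fourier series in the phase, so no small divisors appear. The estimate loses a factor $t^\varepsilon$, which an iteration over scales removes.

\paragraph{Outline.} Section~\ref{S2} studies the linearized problem, and Section~\ref{S3} contains the estimates near the front. Theorems~\ref{T1}, \ref{T2} and \ref{T3} are proved in Sections~\ref{S4}, \ref{S5} and \ref{S6}.

\paragraph{Notations.} We write $\la x\ra=1+|x|$ and $z_+=\max(z,0)$. For $p=(t,x)\in\R^{1+d}$ we set $\|p\|=|t|^{1/2}+|x|$ and $\la p\ra=1+\|p\|$. A second point is denoted $q=(s,y)$, with $z=\lambda_*\cdot x$ and $z'=\lambda_*\cdot y$. The hyperplane $\Sigma=\{z=0\}\subset\R^{1+d}$ carries its Lebesgue measure, and has parabolic dimension $d+1$. The letters $C$ and $c_0$ denote positive constants that may change from line to line.

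On a time interval of length $T\ge2$, the notation $F\lessapprox G$ means that $F\le C_\varepsilon T^\varepsilon G$ for every $\varepsilon>0$. A term is \emph{negligible} if it is $O(T^{-N})$ for every $N$. Finally, $\varpi_T(x)=(1+|x|/\sqrt T)^3$.

\section{The linearized problem on $\Z^d$}\label{S2}

\subsection{Leading edge variables}

A \emph{frame} is a choice of center $x_*\in\R^d$. In that frame we set
\[
x_j(t)=j-c_*t-x_*,\quad z_j=\lambda_*\cdot x_j,\quad p_j(t)=(t,x_j(t)),\quad \phi_j(t)=k_*\cdot j+\omega_*t,\quad w_j=e^{z_j}u_j .
\]
No constant in Sections~\ref{S2} and~\ref{S3} depends on $x_*$ or on the origin of time. Equation \eqref{eq} becomes
\begin{equation}\label{weq}
\frac{\md w}{\md t}=\LL w-e^{z}g(e^{-z}w),\qquad(\LL w)_j=\sum_na_ne^{-\lambda_*\cdot n}w_{j+n}-(\lambda_*\cdot c_*)w_j .
\end{equation}
The symbol of $\LL$ is $\hat\LL(\xi)=\sigma(-\lambda_*+\mbi\xi)-\lambda_*\cdot c_*$. By (H),
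\[
\hat\LL(k_*+\xi)=\mbi\omega_*-\mbi c_*\cdot\xi+\mu(\xi),\qquad \mu(\xi)=-\xi\cdot D\xi+O(|\xi|^3),
\]
and $\Re\hat\LL(\xi)\le-c_0\,\mathrm{dist}(\xi,\{\pm k_*\})^2$ on the torus. Hence $\mathcal E(V):=-\la V,\LL V\ra_{\ell^2}\ge0$ for real $V\in\ell^2$. By Plancherel's theorem,
\begin{equation}\label{diss}
\|\mathscr VV\|_{\ell^2}^2\le C\,\mathcal E(V)
\end{equation}
for every finite-range convolution operator $\mathscr V$ whose symbol vanishes at $\pm k_*$.

The sequence $z_je^{\mbi\phi_j}$ solves $W'=\LL W$, and $z_je^{-\mbi\phi_j}$ solves the adjoint equation. For $A\in\K$ we put
\[
\Psi^A_j(t)=(z_j)_+\,\Re(Ae^{\mbi\phi_j}).
\]
The residual $(\Psi^A)'-\LL\Psi^A$ is then $O(|A|)$ and is supported in $|z|\le C$.

\subsection{The temporal Green's function}

Let $\iota=1$ if $\K=\R$ and $\iota=2$ otherwise. Let $\chi$ be a smooth even cut-off function, equal to $1$ near $0$ and with small support. For $\tau\ge0$ define
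\[
\Gamma(\tau,x)=\frac{\iota}{(2\pi)^d}\int\chi(\xi)e^{\tau\mu(\xi)+\mbi\xi\cdot x}\md\xi,\qquad
\Gamma_0(\tau,x)=\frac1{(2\pi)^d}\int e^{-\tau\xi\cdot D\xi+\mbi\xi\cdot x}\md\xi .
\]
Both functions are extended by $0$ to $\tau<0$. We set $E=\Gamma-\iota\Gamma_0$ and $R_\tau=(1+\tau)^{1/2}$. The Green's function of $W'=\LL W$ splits as
\[
\mathscr G_j(\tau)=\Re\big[e^{\mbi\phi_j(\tau)}\Gamma(\tau,j-c_*\tau)\big]+\mathscr N_j(\tau).
\]
The next lemma is a standard local limit estimate; compare \cite{BFRZ,RS}.

\begin{lem}\label{green}
For every $N$,
\[
|\Gamma(\tau,x)|\le CR_\tau^{-d}(1+|x|/R_\tau)^{-N},\qquad |\mathscr N_j(\tau)|\le Ce^{-c_0\tau}\la j-c_*\tau\ra^{-N}.
\]
Moreover, for $\tau\ge1$,
\[
|E|+R_\tau|\nabla_xE|+R_\tau^2|\partial_\tau E|\le CR_\tau^{-d-1}(1+|x|/R_\tau)^{-N}.
\]
\end{lem}

\begin{proof}
Rescale $\xi=\xi'/R_\tau$. As a function of $\xi'$, the amplitude $\chi e^{\tau\mu}$ is bounded in the Schwartz space. For $\tau\ge1$ it differs from $e^{-\tau\xi\cdot D\xi}$ by $O(R_\tau^{-1})$ in that space, and the $\tau$-derivatives differ by $O(R_\tau^{-3})$. Taking Fourier transforms gives the bounds on $\Gamma$ and $E$. The amplitude of $\mathscr N$ is supported where $\Re\hat\LL\le-c_0$, and integration by parts gives its bound.
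\end{proof}

\subsection{The Green's function with a Dirichlet correction}

Let $\Lambda=\lambda_*\cdot D\lambda_*$, so that $\Re\Lambda>0$. For $z>0$, and $f$ defined on $\R^{1+d}$, set
\[
\mathcal P(\tau,x)=\frac{z}{|\lambda_*|\tau}\Gamma_0(\tau,x),\qquad(\mathscr Bf)(p)=f(p)-\int_\Sigma\mathcal P(p-q)f(q)\,\md q .
\]
We have $|\mathcal P|\le Cz\tau^{-\gamma}e^{-c_0|x|^2/\tau}$. In particular $\int_\Sigma|\mathcal P(p-q)|\md q\le C$. With $\tau=t-s>0$,
\begin{equation}\label{poisson}
\int_\Sigma\mathcal P(p-q)\md q=1,\qquad
\mathscr B[\Gamma_0(\cdot-q)](p)=\Gamma_0(p-q)\big(1-e^{-zz'_+/(\Lambda\tau)}\big)=:\Gamma^{\rm Dir}(p,q).
\end{equation}
Indeed, for real $D$, $\mathcal P$ is the hitting density of the hyperplane for the Brownian motion with generator $\nabla\cdot D\nabla$, and \eqref{poisson} is the classical formula for the killed transition density. Both sides are holomorphic on the convex set of symmetric matrices with positive definite real part, so the identities extend to our $D$.

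For $z_j(t)>0$ and $s\le t$ we define
\[
\DD_{jn}(t,s)=\Re\Big[e^{\mbi(\phi_j(t)-\phi_n(s))}\,\mathscr B[\Gamma(\cdot-p_n(s))](p_j(t))\Big]+\mathscr N_{j-n}(t-s).
\]
Let $W$ be a real, polynomially bounded solution of $W'=\LL W+F$ for $t\ge0$. Its \emph{envelope} is
\[
\psi(t,x)=\sum_n\Gamma(0,x-x_n(t))e^{-\mbi\phi_n(t)}W_n(t)\quad(t\ge0),\qquad \psi=0\quad(t<0).
\]
As a function of $(s,n)$, the expression $\Gamma(p-p_n(s))e^{-\mbi\phi_n(s)}$ solves the adjoint equation for $s<t$. Therefore
\[
\psi(p)=\sum_n\Gamma(p-p_n(0))e^{-\mbi\phi_n(0)}W_n(0)+\int_0^t\sum_n\Gamma(p-p_n(s))e^{-\mbi\phi_n(s)}F_n(s)\,\md s .
\]
We insert $\psi=\mathscr B\psi+(\psi-\mathscr B\psi)$ in Duhamel's formula. For $z_j(t)>0$ this gives the exact identity
\begin{equation}\label{rep}
W_j(t)=h_j(t)+\int_0^t\sum_n\DD_{jn}(t,s)F_n(s)\,\md s+\Re\Big[e^{\mbi\phi_j(t)}\int_\Sigma\mathcal P(p_j(t)-q)\psi(q)\,\md q\Big],
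\end{equation}
where $h_j(t):=\sum_n\DD_{jn}(t,0)W_n(0)$.

\begin{lem}\label{kernel}
Let $p=p_j(t)$, $q=p_n(s)$, $z>0$ and $\tau=t-s\in[0,T]$. For every $N$,
\begin{align}
|\DD_{jn}|&\le C(1+|x-y|/R_\tau)^{-N},\label{Da}\\
\big|\DD_{jn}-\iota\,\Re[e^{\mbi(\phi_j(t)-\phi_n(s))}\Gamma^{\rm Dir}(p,q)]\big|&\le C\la z\ra R_\tau^{-d-2}\ln T\qquad(\tau\ge4),\label{Db}\\
|\DD_{jn}|&\lessapprox\la z\ra\la z'\ra\la p-q\ra^{-d-2},\label{Dc}\\
\textstyle\sum_n|\DD_{jn}|\,\varpi_T(y)&\lessapprox\la z\ra R_\tau^{-1}\varpi_T(x).\label{Dd}
\end{align}
\end{lem}

\begin{proof}
Estimate \eqref{Da} follows from Lemma~\ref{green} and the Gaussian decay of $\mathcal P$, since only time lags smaller than $\tau$ occur.

For \eqref{Db} we must bound
\[
\mathscr B[E(\cdot-q)](p)=\int_\Sigma\mathcal P(p-\tilde q)\,[E(p-q)-E(\tilde q-q)]\,\md\tilde q .
\]
Let $\tilde\tau$ be the time lag between $\tilde q$ and $p$. Where $\tilde\tau\le\tau/2$, the bracket is at most $CR_\tau^{-d-2}\|p-\tilde q\|$. This region contributes at most
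\[
CR_\tau^{-d-2}\int_0^\tau z\,\tilde\tau^{-1}e^{-c_0z^2/\tilde\tau}\md\tilde\tau\le C\la z\ra R_\tau^{-d-2}\ln T .
\]
Where $\tilde\tau\ge\tau/2$, the integral of $|\mathcal P|$ is at most $Cz/R_\tau$ and its supremum is at most $CzR_\tau^{-d-2}$. Moreover $|E(p-q)|\le CR_\tau^{-d-1}$. The integral of $|E(\tilde q-q)|$ over the part of $\Sigma$ with times in $[s,t]$ is at most $C\int_0^1r^{-1/2}\md r+C\int_1^\tau r^{-1}\md r$. This proves \eqref{Db}.

For $\tau\ge4$, formula \eqref{poisson} and the bound $z'\le z+C|x-y|$ give $|\Gamma^{\rm Dir}|\le CzR_\tau^{-d-1}\min(1,z'_+/R_\tau)$. Using \eqref{Db}, or \eqref{Da} when $\tau\le4$, we obtain
\[
|\DD_{jn}|\le C\la z\ra R_\tau^{-d-1}\min(1,\la z'\ra/R_\tau)\ln T .
\]
We use this bound when $|x-y|\le T^\varepsilon R_\tau$, and \eqref{Da} with $N$ large otherwise. This gives \eqref{Dc} and \eqref{Dd}.
\end{proof}

\section{Estimates near the front}\label{S3}

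Fix a large constant $C_0$, on which all constants in this section may depend. A solution $u$ is \emph{tame} on $[0,T]$, in a given frame, if $|u_j|\le C_0$ and $|w_j|\le(T\la x_j\ra)^{C_0}$ there. We call $W$ \emph{admissible} in either of two cases:
\begin{itemize}
\item $W=w$ for a tame solution;
\item $g$ is nondecreasing and $W=\tilde w-w$ for two tame solutions.
\end{itemize}
In both cases, \eqref{weq} and the bound $|g(s)|\le Cs^2$ for $|s|\le C_0$ give
\begin{equation}\label{adm}
W'=\LL W-S,\quad S_j=Q_jW_j,\quad0\le Q_j\le C,\quad|W_j|\le Ce^{z_j},\quad|S_j|\le C(T\la x_j\ra)^{2C_0}e^{-|z_j|}.
\end{equation}
Fix a small $\varepsilon>0$ and let $\ell=T^\varepsilon$. Multiplicative constants may depend on $\varepsilon$, but exponents of $\ell$ do not. We may assume that $T$ is large, and we only consider points with $|x|\le T^{C}$. By \eqref{adm}, $W$ is negligible for $z<-\ell$ and $S$ is negligible for $|z|>\ell$.

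For $p\in\Sigma$, let $B(p)$ be the $\ell^2$ norm of $W(t)$ over the sites with $|z_n|\le\ell$ whose projection on $\lambda_*^\perp$ lies within distance $\ell$ of $x$. We set $W$ and $B$ equal to zero outside $[0,T]$.

\subsection{The layer controls the leading edge}

\begin{lem}\label{outer}
Let $W$ be admissible, $p=p_j(t)$ and $z\ge1$. Up to a negligible term,
\begin{equation}\label{out}
|W_j(t)-h_j(t)|\le C\ell^{C}\int_{q\in\Sigma,\ |y-x|\le2\ell\sqrt T}z\la p-q\ra^{-d-2}B(q)\,\md q .
\end{equation}
\end{lem}

\begin{proof}
Apply \eqref{rep} with $F=-S$. By \eqref{Da} and the decay of $\mathcal P$, points with $|y-x|\ge\ell\sqrt T$ contribute negligibly. So do sources with $|z'|>\ell$. For the other sources we use \eqref{Dc}, together with $|S_n(s)|\le CB(q)$ for all $q=(s,y)\in\Sigma$ within distance $\ell$ of the projection of $x_n(s)$.

Since $\Gamma(0,\cdot)$ is a Schwartz function, $|\psi(q)|\le CB(q)$ on $\Sigma$ up to a negligible term. Finally, $|\mathcal P(p-q)|\le Cz\la p-q\ra^{-d-2}$ for $z\ge1$.
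\end{proof}

Note that the kernel in \eqref{out} has bounded mass:
\begin{equation}\label{mass}
\int_\Sigma\la z\ra\la p-q\ra^{-d-2}\md q\le C .
\end{equation}

\subsection{The boundary estimate}

A \emph{weight} is a positive function $\rho$ on $\R^{1+d}$ such that, for all $p,q$ and all $r\ge1$,
\begin{equation}\label{weight}
\rho(q)\le C\la p-q\ra^C\rho(p),\qquad\int_{q\in\Sigma,\ |y-x|\le r\sqrt T}\la p-q\ra^{-d-2}\rho(q)\,\md q\le Cr^3\rho(p).
\end{equation}
Positive constants, $\la t\ra^{-1/2}\varpi_T(x)$, and $(R+\|p\|)^{-d-2}$ with $R\ge1$ are weights, uniformly in $T$ and $R$. For the second example, use $\int\la t-s\ra^{-3/2}\la s\ra^{-1/2}\md s\le C\la t\ra^{-1/2}$. For the third, split the integral according to whether $\|q\|\ge\|p\|/2$. Positive linear combinations of weights are weights.

\begin{prop}\label{key}
Let $W$ be admissible, $\rho$ a weight and $N_0\ge1$. Suppose that
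\[
|W_j(0)|\lessapprox\la z_j\ra^{N_0}\rho(p_j(0))\ \text{ for all }j,\qquad|h_j(t)|\lessapprox\la z_j\ra^{N_0}\rho(p_j(t))\ \text{ for }z_j\ge1 .
\]
Then, up to negligible terms, $B\le C\ell^C\rho$ on $\Sigma$, and $|W_j(t)|\lessapprox\la(z_j)_+\ra^{N_0}\rho(p_j(t))$.
\end{prop}

\begin{proof}
We omit negligible terms. Let $L=\ell^{N_1}$, where $N_1\ge2$ is chosen in Step 3 independently of $\varepsilon$. We take $\varepsilon$ so small that $L\le T^{1/4}$. For $p\in\Sigma$ define
\[
\bar B(p)^2=\frac1{L^{d+1}}\int_{q\in\Sigma,\ \|q-p\|\le L}B(q)^2\md q,\qquad
P(p)^2=\frac1{L^{d+2}}\int\sum_{n:\ \|p_n(s)-p\|\le8L}W_n(s)^2\,\md s,
\]
\[
K(p)=L(L+\|p\|)^{-d-2}\,\mathbf 1_{|x|\le4\ell\sqrt T}.
\]
Convolutions are taken on $\Sigma$. The exponents $C_1$ and $C_2$ below do not depend on $N_1$.

\paragraph{Step 1: Outer estimate.} We claim that
\begin{equation}\label{step1}
P\le CL^C\rho+C\ell^{C_1}K*\bar B .
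\end{equation}
The ball of radius $20L$ about $p$ in $\Sigma$ is covered by boundedly many balls of radius $L/2$. On each of them, the root mean square of $B$ is at most $C\min\bar B$. Hence
\begin{equation}\label{cover}
L^{-d-1}\int_{\|q-p\|\le20L}B^2\,\md q\le C\,(K*\bar B)(p)^2 .
\end{equation}
This controls the contribution to $P$ of the sites with $z\le1$.

For the other sites we use \eqref{out}. The term $h$ contributes at most $CL^C\rho(p)$. The part of the integral where $\|q-p\|\ge20L$ is at most $CK*\bar B(p)$. In the remaining part we apply the Cauchy-Schwarz inequality with \eqref{mass}, and then sum over the sites and integrate in time. For fixed $q$, this sum of the kernel is at most $CL$. So \eqref{cover} applies again, and \eqref{step1} follows.

\paragraph{Step 2: Energy inequality.} Let $\eta$ be a smooth function on $\R^{1+d}$, equal to $1$ within parabolic distance $2L$ of $p$ and to $0$ beyond $4L$. We choose it with $L|\nabla\eta|+L^2|\nabla^2\eta|+L^2|\partial_t\eta|\le C$. Put $V_n(s)=\eta(p_n(s))W_n(s)$. By Taylor's formula,
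\[
V'=\LL V-QV-\sum_{i=1}^d(\partial_{x_i}\eta)\,\mathscr V_iW+\mathscr R .
\]
Here $\mathscr V_i$ has symbol $\partial_i\sigma(-\lambda_*+\mbi\xi)+(c_*)_i$, and $\|\mathscr R\|_{\ell^2}\le CL^{-2}\|W\|_{\rm box}$, where $\|W\|_{\rm box}$ is the $\ell^2$ norm over the sites that enter $P(p)$. By (H), the symbol of $\mathscr V_i$ vanishes at $\pm k_*$.

We take the scalar product with $V$, and use $Q\ge0$ and
\[
\|\eta\mathscr V_iW-\mathscr V_iV\|_{\ell^2}\le CL^{-1}\|W\|_{\rm box}.
\]
With \eqref{diss} and Young's inequality, this gives
\[
\frac{\md}{\md s}\|V\|_{\ell^2}^2+\mathcal E(V)\le CL^{-2}\|W\|_{\rm box}^2 .
\]
Since $\|V(0)\|_{\ell^2}\le CL^C\rho(p)$, integration yields
\begin{equation}\label{step2}
\sup_s\|V(s)\|^2_{\ell^2}+\int_0^T\mathcal E(V)\,\md s\le CL^C\rho(p)^2+CL^dP(p)^2 .
\end{equation}

\paragraph{Step 3: Poincar\'e inequality.} Let $n_0$ be a signed coordinate vector with $\lambda_*\cdot n_0>0$, and let $k=k_*\cdot n_0$. Define
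\[
(\mathscr VV)_j=\begin{cases}V_j-2\cos k\,V_{j-n_0}+V_{j-2n_0}&\text{if }k\notin\pi\Z,\\ V_j-\cos k\,V_{j-n_0}&\text{if }k\in\pi\Z.\end{cases}
\]
The symbol of $\mathscr V$ vanishes at $\pm k_*$, and the corresponding recurrence has a bounded fundamental solution. We solve this recurrence along each lattice line, starting just behind $z=-\ell$, where $V$ is negligible. With \eqref{diss}, we obtain
\[
\sum_{|z_n|\le\ell}V_n^2\le C\ell^2\,\mathcal E(V).
\]
Together with \eqref{step2}, this gives $\bar B^2\le CL^C\rho^2+C\ell^{d+1}L^{-1}P^2$. By \eqref{step1},
\[
\bar B\le CL^C\rho+C\ell^{C_2}L^{-1/2}K*\bar B .
\]
We now fix $N_1=2C_2+2$, so that the last coefficient is $C/\ell$.

\paragraph{Step 4: Conclusion.} The function $L(L+\|p\|)^{-d-2}$ has bounded mass on $\Sigma$, and its convolution square is at most a constant times itself. Thus, by \eqref{weight}, $K^{*i}*\rho\le C_iL\ell^3\rho$ for each $i\ge1$.

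We iterate the last inequality $M$ times. By tameness the remainder is at most $C_M\ell^{-M}T^C$, which is $O(T^{-N})$ for a suitable $M=M(N,\varepsilon)$. Therefore $\bar B\le CL^C\rho$. Then \eqref{step1} and \eqref{step2} give $B(p)\le\sup_s\|V(s)\|_{\ell^2}\le CL^C\rho(p)$.

This bounds $W$ for $z\le1$. For $z\ge1$ we use \eqref{out} and \eqref{weight}. Since $\varepsilon$ is arbitrarily small, the proof is complete.
\end{proof}

\subsection{Improvement across scales}

\begin{lem}\label{window}
Let $W$ be admissible on $[0,T]$. Let $A\in\K$ and $\delta\ge0$ satisfy $|A|\le1\le|A|+\delta$, and suppose that $|W_j(0)-\Psi_j^A(0)|\le\delta\,\varpi_T(x_j)$ for all $j$. Then, for $T/2\le t\le T$ and $|x_j|\le T^{C_0}$,
\[
|W_j(t)-\Psi^A_j(t)|\lessapprox|A|+\delta\,T^{-1/2}\la(z_j)_+\ra\,\varpi_T(x_j).
\]
\end{lem}

\begin{proof}
We first apply \eqref{rep} to $\Psi^A$ itself. Its residual is $O(|A|)$ and is supported in $|z|\le C$, and its envelope is $O(|A|)$ on $\Sigma$. By \eqref{Dc} and \eqref{mass}, $\sum_n\DD_{jn}(t,0)\Psi^A_n(0)$ differs from $\Psi_j^A(t)$ by a term $\lessapprox|A|$. With \eqref{Dd}, we deduce
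\[
|h_j(t)-\Psi_j^A(t)|\lessapprox|A|+\delta\la z_j\ra\la t\ra^{-1/2}\varpi_T(x_j).
\]
So Proposition~\ref{key} applies with $\rho=|A|+\delta\la t\ra^{-1/2}\varpi_T(x)$ and $N_0=1$. It gives the claim for $z\le1$. For $z\ge1$ we insert the bound on $B$ in \eqref{out}, using \eqref{mass} for the first term of $\rho$ and \eqref{weight} for the second.
\end{proof}

Let $|A|=1$. We say that $u$ satisfies $(I_T)$ at time $t$, in a given frame, if
\[
|u_j(s)|\le C_0\quad\text{and}\quad|w_j(s)-\Psi^A_j(s)|\le T^{1/8}\varpi_T(x_j(s))\qquad\text{for all $j$ and all }s\in[t-T,t].
\]
This implies that $u$ is tame on $[t-T,t]$. The next lemma removes the loss $T^\varepsilon$. It does not require $g$ to be monotone.

\begin{lem}\label{boot}
There are $T_0$ and $C$, depending only on $C_0$ and on the equation, such that $(I_T)$ with $T\ge T_0$ implies
\[
|w_j(t)-\Psi^A_j(t)|\le C\la x_j(t)\ra^{1/2}\quad\text{for }|x_j(t)|\le\sqrt T .
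\]
\end{lem}

\begin{proof}
We first show that $(I_T)$ implies $(I_{\sqrt T})$ for $T\ge T_0$. For $|x|\le\sqrt T$ and times in $[t-T/2,t]$, Lemma~\ref{window} with $\delta=T^{1/8}$ bounds $|w-\Psi^A|$ by
\[
CT^{1/32}\big(1+T^{-3/8}\la x\ra\big)\le T^{1/16}\varpi_{\sqrt T}(x).
\]
For $|x|\ge\sqrt T$, we simply have $T^{1/8}\varpi_T(x)\le\varpi_{\sqrt T}(x)$.

Now let $\sqrt{T_0}\le|x|\le\sqrt T$. Choose $T'=T^{2^{-i}}$ with $T'^{1/4}<|x|\le T'^{1/2}$. Then $T'\ge T_0$, so $(I_{T'})$ holds. It gives $|w-\Psi^A|\le8T'^{1/8}\le8|x|^{1/2}$. For $|x|\le\sqrt{T_0}$, we use $|w|\le C_0e^z$.
\end{proof}

\section{Logarithmic delay of the level sets}\label{S4}

\subsection{Sharp asymptotics in the leading edge}

Let $u^0\in\mathcal X$, and use the frame $x_*=0$. Then $w$ solves a linear equation $w'=\LL w-Qw$ with $0\le Q\le C$ and $w(0)\in\ell^2$. So $\|w(t)\|_{\ell^2}$ is nonincreasing, and $u$ is tame on every interval $[0,T]$. Moreover $S=Qw$ satisfies $|S_j|\le Ce^{-|z_j|}$.

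By \eqref{Dc} and the definition of $\mathcal X$, we have $|h_j(t)|\lessapprox\la z_j\ra\la p_j(t)\ra^{-d-2}$. Given $p=p_j(t)$, we apply Proposition~\ref{key} with $\rho=\la\cdot\ra^{-d-2}$ and $T=2\la p\ra^2$. We then interpolate with the exponential bounds on $w$ and $S$. For all $\varepsilon>0$ and $N$, this gives
\begin{equation}\label{decay}
|w_j(t)|\le C\la z_+\ra\la p\ra^{-d-2+\varepsilon},\qquad|S_j(t)|+\mathbf 1_{z\le0}|w_j(t)|\le C\la z\ra^{-N}\la p\ra^{-d-2+\varepsilon}.
\end{equation}
The constants are uniform on bounded subsets of $\mathcal X$. Summing over $j$, we find
\begin{equation}\label{moments}
\|w(t)\|_{\ell^1}\le C\la t\ra^{-1/2+\varepsilon},\qquad\sum_j\la z_j\ra|S_j(t)|\le C\la t\ra^{-3/2+\varepsilon},\qquad\sum_j\la x_j\ra^2|w_j(t)|\le C\la t\ra .
\end{equation}
The third bound follows from Duhamel's formula, Lemma~\ref{green} and $\sum_j\la x_j\ra^2|S_j(t)|\le C\la t\ra^{-1/2+\varepsilon}$.

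The moment $M(t)=\sum_jz_je^{-\mbi\phi_j}w_j(t)$ satisfies $M'=-\sum_jz_je^{-\mbi\phi_j}S_j$. Hence $M(t)=M_\infty+O(t^{-1/2+\varepsilon})$ for some $M_\infty$. We define
\[
\alpha(u^0)=\iota\,\Gamma_0(1,0)\,\Lambda^{-1}M_\infty\in\K .
\]
By \eqref{decay} and dominated convergence, $\alpha$ is continuous on $\mathcal X$. Since $\|w(t)\|_{\ell^1}\to0$, translating $u^0$ by $n\in\Z^d$ multiplies $\alpha$ by $e^{-\nu_*\cdot n}$.

\begin{lem}\label{far}
For $t\ge2$, $|x_j(t)|\le3t^{1/4}$ and every $\varepsilon>0$,
\[
t^{\gamma}w_j(t)=\Psi^\alpha_j(t)+O\big(t^\varepsilon(1+t^{-1/10}(z_j)_+)\big).
\]
\end{lem}

\begin{proof}
For $z\le1$ this is \eqref{decay}. For $z\ge1$ and $t$ large, we apply Lemma~\ref{outer} on $[t_1,t]$, where $t_1=t^{1/5}$. By \eqref{decay} and \eqref{mass},
\[
\Big|w_j(t)-\sum_n\DD_{jn}(t,t_1)w_n(t_1)\Big|\lessapprox\int_{q\in\Sigma,\ s\ge t_1}z\la p-q\ra^{-d-2}\la q\ra^{-d-2}\md q\le Ct^{-\gamma}\big(1+zt_1^{-1/2}\big).
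\]
By \eqref{Db} and \eqref{moments}, replacing $\DD$ by its continuum part costs $\lessapprox zt^{-\gamma}t_1^{-1/2}$.

Next, the explicit formula \eqref{poisson} gives, for $q=(t_1,y)$,
\[
\big|\Gamma^{\rm Dir}(p,q)-\Gamma_0(1,0)\Lambda^{-1}t^{-\gamma}zz'_+\big|\le Ct^{-\gamma}zz'_+\,\frac{|x|+|y|+\sqrt{t_1}}{\sqrt t}.
\]
By \eqref{moments}, the sum of this error against $|w(t_1)|$ is at most
\[
Czt^{-\gamma-1/2}\big(t^{1/4}t_1^{1/2}+t_1\big)\le Czt^{-\gamma-1/10}.
\]
Finally, \eqref{decay} and the convergence of $M$ give $\sum_n(z_n)_+e^{-\mbi\phi_n}w_n(t_1)=M_\infty+O(t_1^{-1/2+\varepsilon})$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}

\paragraph{Step 1: Position of the front.} Suppose $\alpha\ne0$. Let $t$ be large, $A=\alpha/|\alpha|$ and $T=t^{1/5}$. Consider any frame whose center satisfies
\begin{equation}\label{frame}
\lambda_*\cdot x_*=\ln(|\alpha|t^{-\gamma}),\qquad|x_*|\le\tfrac32t^{1/4}.
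\end{equation}
Compared with the frame $x_*=0$, the variable $w$ is multiplied by $t^\gamma/|\alpha|$, and $z$ is shifted by $O(\ln t)$.

In the new frame, and for times in $[t-T,t]$, we have two bounds on $|w-\Psi^A|$. For $|x|\le t^{1/4}$, Lemma~\ref{far} gives the bound $Ct^\varepsilon(1+|x|/\sqrt T)$. For $|x|\ge t^{1/4}$, \eqref{decay} gives $Ct^\varepsilon|x|\le\varpi_T(x)$. Hence $(I_T)$ holds at time $t$. Since $|u|\le M_0+1$ at large times, $C_0$ can be chosen independently of $u^0$.

Given a site $j$ with $|j-c_*t|\le t^{1/4}$, put $z=\lambda_*\cdot(j-c_*t)+\gamma\ln t-\ln|\alpha|$. We take for $x_*$ the projection of $j-c_*t$ on the hyperplane in \eqref{frame}. Then $|x_j|=|z|/|\lambda_*|$, and Lemma~\ref{boot} yields
\begin{equation}\label{sharp}
e^zu_j(t)=z_+\Re(Ae^{\mbi\phi_j})+O(\la z\ra^{1/2})\qquad\text{for }|z|\le T^{1/4},
\end{equation}
with a constant independent of $u^0$. For $z\ge T^{1/4}$, $u_j(t)$ tends to $0$ uniformly, by the $\ell^2$ bound in the frame $x_*=0$. This gives the upper bound on $r_m(t)$.

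If $\K=\R$, then $|\Re(Ae^{\mbi\phi_j})|=1$. Otherwise some component $(k_*)_i$ is not in $\pi\Z$, and $|\Re(Ae^{\mbi\phi})|\ge c_0$ at one of any two sites $j$ and $j+e_i$. We apply this near the point of the ray where $z$ equals a large fixed constant. Then \eqref{sharp} produces a site where $|u|\ge m_0$, with $m_0>0$ independent of $u^0$. This proves (i).

\paragraph{Step 2: Nonvanishing of $\alpha$.} We return to the frame $x_*=0$. Let $f$ be as in (ii), and write $\hat f=\sum_nf_ne^{-\nu_*\cdot n}$. Let $n_0$ be a signed coordinate vector with $\lambda_*\cdot n_0>0$. For a large integer $R$ and $R^{-d-4}\le|\delta|\le1$, set
\[
\tilde u^0_j=u^0_j+\delta e^{-R\lambda_*\cdot n_0}f_{j-Rn_0}.
\]
Assume either that $u^0=0$ or that $g$ is nondecreasing. By the $\ell^2$ bound, $W=\tilde w-w$ is admissible, with $C_0$ independent of $R$ and $\delta$.

The initial value $W(0)$ is $O(\delta)$ and is supported near $Rn_0$. At such points $q$ we have $\la z\ra\la p-q\ra\ge c_0(R+\|p\|)$ for all $p$. By \eqref{Dc}, Proposition~\ref{key} therefore applies with
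\[
\rho=|\delta|R\,(R+\|p\|)^{-d-2},\qquad N_0=d+3 .
\]
We take $T=(R+\|p\|)^2$ and interpolate with $|\tilde S-S|\le Ce^{-|z|}$. This gives
\[
|\tilde S_j-S_j|\le C|\delta|R\,\la z_j\ra^{-3}(R+\|p_j\|)^{-d-3/2}.
\]
Hence $\int_0^\infty\sum_j|z_j||\tilde S_j-S_j|\,\md t\le C|\delta|R^{1/2}$, and
\begin{equation}\label{pert}
\tilde M_\infty-M_\infty=\delta\Big[R\,(\lambda_*\cdot n_0)\,e^{-\mbi Rk_*\cdot n_0}\hat f+O(R^{1/2})\Big].
\end{equation}
The right-hand side is nonzero for large $R$.

Take $u^0=0$. Every small $\varepsilon\ne0$ can be written as $\delta e^{-R\lambda_*\cdot n_0}$ with $R$ large and $e^{-\lambda_*\cdot n_0}\le|\delta|\le1$. So (ii) follows from \eqref{pert} by translation.

Now let $g$ be nondecreasing and $\alpha(u^0)=0$, and take $\delta=R^{-d-4}$. Then $\|\tilde u^0-u^0\|_{\mathcal X}\le C/R$ and $\alpha(\tilde u^0)\neq0$. This proves (iii).\qed

\section{Convergence to the quasi-periodic critical fronts}\label{S5}

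This section proves Theorem~\ref{T2}, so $g$ is nondecreasing. For $A\in\K$ with $|A|=1$, we call \emph{$A$-front} a bounded entire solution such that, in the frame $x_*=0$,
\begin{equation}\label{Afront}
|w_j(t)-\Psi^A_j(t)|\le C\la z_j(t)\ra^{1/2}\quad\text{for all $j$ and $t$}.
\end{equation}

\paragraph{Step 1: Uniqueness.} The difference $W$ of two $A$-fronts is admissible on $[t-T,t]$, and satisfies $|W|\le CT^{1/4}\varpi_T$. We apply Lemma~\ref{window} with amplitude $0$. For fixed $(t,j)$ it gives $|W_j(t)|\lessapprox T^{-1/4}$. Letting $T\to\infty$, we conclude that $W=0$.

\paragraph{Step 2: Existence.} Let $u^T$ be the solution with $w(-T)=\Psi^A(-T)$. It is bounded uniformly in $T$. The difference $V=w-\Psi^A$ vanishes at time $-T$ and solves
\[
V'=\LL V-QV+F,\qquad 0\le Q\le C,\quad|F|\le C .
\]
Here $F$ collects the residual of $\Psi^A$ and the term $e^zg(e^{-z}\Psi^A)$. With $\eta_j=e^{-|j-j_1|/T}$ and $j_1$ arbitrary, we have
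\[
\frac{\md}{\md t}\|\eta V\|_{\ell^2}^2\le\frac CT\|\eta V\|_{\ell^2}^2+CT^{d/2}\|\eta V\|_{\ell^2}.
\]
So $|V|\le CT^{\gamma}$ on $[-T,T]$, and $u^T$ is tame in every frame centered on $\lambda_*^\perp$.

Fix $t\in[-T/2,T]$ and let $T'=T+t$. Lemma~\ref{window} with $\delta=0$ gives $|V|\lessapprox1$ on $[t-T'/2,t]$ for $|x|\le T'^{C_0}$. For larger $|x|$ we have $CT^\gamma\le\varpi_{T'/2}(x)$, provided $C_0$ is large. Thus $(I_{T'/2})$ holds at time $t$ in all these frames. By Lemma~\ref{boot}, \eqref{Afront} holds for $|z_j|\le c_0\sqrt T$, with $C$ independent of $T$, $t$ and $A$.

By the Arzel\`a-Ascoli theorem, $u^T$ converges along a sequence $T\to\infty$ to an $A$-front $U^A$. By uniqueness, the whole family converges. The same compactness argument shows that $U^A_j(t)$ is continuous in $(A,t)$.

\paragraph{Step 3: The hull function.} Every $\zeta\in\K\setminus\{0\}$ can be written uniquely as $Ae^{\sigma_*t}$ with $|A|=1$. We set $H(\zeta)=U^A_0(t)$ and $H(0)=0$. Then $H$ is bounded, and \eqref{Afront} gives \eqref{Hasym}. In particular $H$ is continuous.

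Given $n\in\Z^d$, choose $s$ with $\lambda_*\cdot(n-c_*s)=0$. Then $U^A_{j+n}(t+s)$ is an $A'$-front, where $A'=Ae^{\nu_*\cdot n+\sigma_*s}$. By Step 1, this means that
\[
U_n^A(t)=H(Ae^{\nu_*\cdot n+\sigma_*t})\quad\text{for all $n$ and $t$}.
\]
Other values of $|A|$ correspond to time shifts. Conversely, any function with the properties of $H$ generates $A$-fronts, so $H$ is unique.

\paragraph{Step 4: Convergence.} Let $t$, $A$, $T=t^{1/5}$, $j$, $z$ and the frame be as in Step 1 of the proof of Theorem~\ref{T1}. We compare $u$ with the entire solution
\[
\tilde u_n(s)=H(\alpha t^{-\gamma}e^{\nu_*\cdot n+\sigma_*s})=H(Ae^{-z_n(s)+\mbi\phi_n(s)}).
\]
It satisfies \eqref{Afront} in this frame, while $u$ satisfies $(I_T)$. Hence $|w-\tilde w|\le CT^{1/4}\varpi_T$ at time $t-T$. Lemma~\ref{window} gives
\[
|u_j(t)-\tilde u_j(t)|\lessapprox T^{-1/4}\la z_+\ra e^{-z}\qquad\text{for }|z|\le T^{1/4}.
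\]
The right-hand side tends to $0$ uniformly when $z$ is bounded below. For $z\ge T^{1/4}$, both $u_j(t)$ and $\tilde u_j(t)$ tend to $0$ uniformly, with no restriction on $|j-c_*t|$. This proves \eqref{conv}, including the statement for $d=1$.\qed

\section{The pattern in the wake}\label{S6}

We now prove Theorem~\ref{T3}. Step 1 is the classical hyperbolicity argument near the anti-integrable limit \cite{AA}.

\paragraph{Step 1: Convergence to an equilibrium.} Here $M_0\le\sqrt{1.1}$. So $|u|\le1.1$ after some time, and the coupling term at each site is then at most $0.11$ in absolute value. Since $s-s^3\ge0.12$ on $[1/8,0.9]$, a site that exceeds $1/8$ enters $I_+=[0.9,1.1]$ and stays there. The same holds for $I_-=-I_+$. Thus each site eventually remains in one of $I_+$, $I_-$ and $I_0=[-1/8,1/8]$.

On each of these intervals, $1-3s^2$ has constant sign and modulus at least $0.95$. Consider two entire solutions that stay in the same product of such intervals, and let $V$ be their difference. We integrate the equation for $V_j$ from $-\infty$ or from $+\infty$, according to this sign. This gives $\sup|V|\le\frac{0.1}{0.95}\sup|V|$, so $V=0$. Such an entire solution is therefore unique, and hence stationary. Every pointwise limit of time translates of $u$ is of this kind, with the same intervals. So $u(t)$ converges pointwise to an equilibrium $u^\infty$.

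\paragraph{Step 2: The signs.} Since $g$ is odd, $H$ is odd by uniqueness. Define the open set
\[
\Theta=\{\theta\ |\ H(e^{\mbi\theta+\sigma_*s})>1/8\text{ for some }s\in\R\}.
\]
By the trapping property of Step 1, $\Theta$ is disjoint from $\Theta+\pi$. If $\Theta$ were empty, every front would stay in $I_0^\Z$ and would therefore vanish, contradicting \eqref{Hasym}.

Define $t_j$ by $\lambda_*c_*t_j=\lambda_*j+\frac32\ln(j/c_*)-\ln|\alpha|$. Then $\arg\alpha+k_*j+\omega_*t_j=\theta_j$ for a suitable $\theta_\infty$. Theorem~\ref{T2} gives
\[
u_j(t_j+s)-H(e^{\mbi\theta_j+\sigma_*s})\longrightarrow0\quad\text{as }j\to\infty,
\]
locally uniformly in $s$. For a compact $\mathcal K\subset\Theta$, a bounded range of $s$ suffices in the definition of $\Theta$, with a uniform margin above $1/8$. So, for large $j$, $\theta_j\in\mathcal K$ implies $u_j^\infty\in I_+$. Likewise $\theta_j\in\mathcal K+\pi$ implies $u^\infty_j\in I_-$.

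If $\kappa_*/\pi$ is irrational, the $\theta_j$ are dense modulo $2\pi$ along every arithmetic progression, because their increments converge to an irrational rotation. The same is true if $\kappa_*/\pi$ is rational and $\omega_*\neq0$, because $\beta_*\ln j$ diverges with vanishing increments. In both cases, $u^\infty$ takes each sign infinitely often along every progression. So it is not eventually periodic.

\paragraph{Step 3: The model \eqref{model}.} First let $a=0$, so that $k_*=\pi/2$ and $\omega_*=0$. The sequence $v_n=(-1)^nu_{2n}$ solves
\[
v_n'=v_n-v_n^3+b(v_{n+1}+v_{n-1}),
\]
which preserves positivity. If $\Re A>0$, then $v\ge0$ for the approximations $u^T$ of Section~\ref{S5}, and hence for $U^A$. So $v_0'\ge v_0-v_0^3$. By \eqref{Hasym}, $v_0>0$ for very negative times, so $v_0$ eventually exceeds $1/8$. Thus $\Theta\supset(-\frac\pi2,\frac\pi2)$.

The constants in Sections~\ref{S2} and~\ref{S3}, and hence the constant in \eqref{Afront}, are uniform for $a$ near $0$. Indeed $c_*$, $\lambda_*$, $k_*$ and $D$ vary continuously, and the inequalities in (H) remain uniformly strict. By compactness and uniqueness of the fronts, $H(\zeta)$ is continuous in $(a,\zeta)$. The last claim of the theorem follows from the compactness of $[-\frac\pi2+\delta,\frac\pi2-\delta]$.\qed

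\appendix
\section{Verification of Hypothesis (H)}\label{app}

Consider \eqref{model} with $|a|<4b$, and let $\mathsf m(\lambda)=\max_\xi\Re\sigma(-\lambda+\mbi\xi)$. The dependence of $\Re\sigma$ on $\xi_1$ is through
\[
2a\cosh\lambda_1\cos\xi_1-2b\cosh2\lambda_1\cos2\xi_1,
\]
which is a concave quadratic polynomial in $\cos\xi_1$. So the maximum is nondegenerate, and it is attained only at $\pm(k,0,\dots,0)$, where
\[
\cos k=\frac{a\cosh\lambda_1}{4b\cosh2\lambda_1}\in(-1,1).
\]
Its value is
\[
\mathsf m(\lambda)=a_0+2b\cosh2\lambda_1+\frac{a^2\cosh^2\lambda_1}{4b\cosh2\lambda_1}+2\sum_{i\ge2}\cosh\lambda_i .
\]
This function is smooth and superlinear, and is minimal at $\lambda=0$. The state $0$ is unstable exactly when $\mathsf m(0)>0$.

In that case, for each unit vector $e_*$ there is a positive multiple $c_*$ of $e_*$ such that $\min_\lambda(\mathsf m(\lambda)-\lambda\cdot c_*)=0$. Let $\lambda_*$ be a minimizer and $k_*$ the corresponding maximizer. Criticality in $\xi$ gives $\Im\nabla\sigma(\nu_*)=0$, and criticality in $\lambda$ gives $\Re\nabla\sigma(\nu_*)=-c_*$. The Hessian of $\Re\sigma$ in $\xi$ is $-2\,\Re D$. So (H) holds.

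For $d=1$, a direct computation gives
\[
\omega_*=-\frac{2a\sin k_*\,\sinh^3\lambda_*}{\cosh2\lambda_*},
\]
which is nonzero when $a\ne0$. By the implicit function theorem, $\nu_*$ and $c_*$ depend smoothly on the coefficients. We differentiate the identity $\sigma(\nu_*)/c_*+\nu_*=\mbi\kappa_*$ with respect to $a_0$, and use $\sigma'(\nu_*)=-c_*$. Separating real and imaginary parts yields
\[
\frac{\partial\kappa_*}{\partial a_0}=-\frac{\omega_*}{\lambda_*c_*^2}\neq0 .
\]

\end{document}
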